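\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pp}{\mathfrak p}
\newcommand{\BB}{\mathbf B}
\newcommand{\eps}{\varepsilon}

\title[Large singular sets of stationary Yang--Mills connections]{Stationary Yang--Mills connections with singular sets of infinite codimension five measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The singular set of a stationary Yang--Mills connection in dimension $n$ is expected to have codimension five. We show that this expectation fails at the level of Hausdorff measure: for $n\geq 29$ we construct a smooth metric and a stationary connection whose singular set has infinite $(n-5)$-dimensional measure in every neighborhood of a point. The main step is the construction of stationary connections on Euclidean $\R^5$ with a fixed structure group, a fixed energy bound, and arbitrarily many singular points. We end with some open questions.
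\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In supercritical dimensions, variational methods in gauge theory produce bundles with singularities. For minimizers in the first supercritical dimension these are well understood. In the abelian case, the closure theorem of Petrache and Rivi\`ere \cite{PR1} and the boundary trace of Petrache \cite{P1} give minimizers on $B^3$, whose interior singularities are isolated \cite{P2}. The same is true for the nonabelian Plateau problem on $B^5$ \cite{PR2}. The last section of \cite{P1} asks how much of the regularity theory survives when minimality is replaced by stationarity. We study this question for the Yang--Mills energy itself.

\subsection{The size of the singular set}
We use the class of solutions introduced by Tian \cite{Ti}.

\begin{definition}
A connection $A$ over $(M^n,g)$ is an \textbf{admissible Yang--Mills connection} if $F_A\in L^2_{loc}$, and $A$ is smooth and Yang--Mills outside a closed set of locally finite $\mathcal H^{n-4}$-measure. It is \textbf{stationary} if the stress tensor
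$$\mathsf T(V,V')=|F_A|^2g(V,V')-2\langle\iota_VF_A,\iota_{V'}F_A\rangle$$
is divergence free in the sense of distributions. We call $\Sing(A)$ the set of points having no neighborhood on which $A$ is gauge equivalent to a smooth connection.
\end{definition}

For stationary connections one has $\mathcal H^{n-4}(\Sing(A))=0$, by the work of Tian and Tao--Tian \cite{Ti,TT}. See \cite{MR,CR} for other classes of weak solutions. Tian conjectured that the singular set has codimension at least five (see \cite[Section 5.3]{Ti}). This can be asked in two strengths:
\begin{itemize}
\item \textit{Dimension:} $\Sing(A)$ has Hausdorff dimension at most $n-5$.
\item \textit{Measure:} $\Sing(A)$ has locally finite $\mathcal H^{n-5}$-measure.
\end{itemize}
The second statement is the one which holds for the minimizers of \cite{PR2}. For stationary connections, Wang \cite{Wa} proved it for each quantitative $(n-5)$-stratum, with a bound in terms of the energy, by the method of Naber and Valtorta \cite{NV}. Our main result is that it is false for the whole singular set.

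Throughout the paper $G=SU(2)^6$, and the norm is such that a unit instanton on $S^4$ has energy $8\pi^2$.

\begin{theorem}\label{main}
Let $n\geq29$. There are a $C^\infty$ metric on the closed unit ball of $\R^n$, arbitrarily $C^\infty$-close to the Euclidean one, and a stationary admissible Yang--Mills $G$-connection $A$ of finite energy, such that
$$\mathcal H^{n-5}(\Sing(A)\cap U)=\infty\quad\text{for every neighborhood $U$ of the origin.}$$
\end{theorem}

It rests on the following result, which holds in the lowest possible dimension and for the flat metric.

\begin{theorem}\label{flat}
For every integer $j\geq4$ there is a stationary admissible Yang--Mills $G$-connection on Euclidean $\R^5$ with exactly $j$ singular points, such that
$$\int_{B_r(x)}|F_A|^2\leq48\pi^2r\quad\text{for all }x\in\R^5,\ r>0.$$
\end{theorem}

Taking products, we see that for no $n\geq5$ does the energy of a stationary connection on a Euclidean ball bound the $\mathcal H^{n-5}$-measure of its singular set in a smaller ball.

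\begin{rmk}
By block embedding, both theorems hold for $SU(N)$, $N\geq12$. The singular set in Theorem \ref{main} is contained in countably many smooth $(n-5)$-manifolds. Thus we neither prove nor disprove the dimension statement above. The bound $n\geq29$ comes from the way in which we correct the metric.
\end{rmk}

\subsection{Dipoles and balanced cones: a comparison with harmonic maps}
The cone over a harmonic sphere is stationary exactly when its energy has barycenter zero; see \cite{BCL}. Han, Li and Wen \cite{HLW} proved the same for Yang--Mills cones, and used direct sums of off-center cones with cancelling barycenters to show that stationarity is not weakly closed. Our singular points are modelled on sums of this kind.

A \emph{dipole} is a thin tube of instantons joining two singular points. Dipoles are a classical tool for building nonstationary harmonic maps \cite{BCL,HLP,Ri}. We place them on a ray of the cone over the standard instanton \cite{BPST}. To leading order the radius $\lambda(t)$ of the tube then solves
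\begin{equation}\label{ode}
\lambda''+3t^{-2}\lambda=0.
\end{equation}
Since $3>1/4$, solutions oscillate. We put a dipole between consecutive zeros, alternating between two $SU(2)$ factors, so that the forces at each junction cancel. The two ends of the chain are held by cones in the remaining factors. The number of factors does not depend on the length of the chain, and this gives Theorem \ref{flat}. The gluing is an infinite dimensional reduction in the spirit of Brendle \cite{Br} and del Pino, Kowalczyk and Wei \cite{DKW}.

For Theorem \ref{main} we start from a connection singular along a plane of codimension five. Over a sequence of disjoint slabs we open this plane into longer and longer chains, at a scale vanishing to infinite order on the sides of each slab. The idea of resolving a singular cylinder at such a scale, and absorbing the error in a smooth metric, is due to Simon \cite{Si}. Related recent constructions are the stationary varifolds of De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS}, and the stationary harmonic maps with singular sets of codimension two of Jiang, Li and Yu \cite{JLY}. In our problem there is no target geometry to choose, and one metric has to correct several equations at once.

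\subsection{Outline of the paper}
Section \ref{equiv} reduces the problem to scalar equations. In Section \ref{chains} we build the chains and prove Theorem \ref{flat}. Section \ref{jacobi} provides the Jacobi fields needed to correct the metric, and Section \ref{opening} contains the proof of Theorem \ref{main}. The last section lists some questions.

\section{Equivariant connections and instanton cones}\label{equiv}
We write $X=(t,y)\in\R\times\mathbb H=\R^5$, $\rho=|y|$, $r=|X|$. We call $\{\rho=0\}$ the axis, and identify $p\in\R$ with $(p,0)$. Sometimes there are further Euclidean variables $\zeta$.

All functions depend on $y$ only through $\rho$. Such a function is smooth if and only if it is a smooth function of $(t,\rho^2,\zeta)$, so we may equally regard $y$ as a variable in $\R^2$ or in $\R^6$. The notation $\varphi=O_*(r^b)$ means that $|(r\nabla_X)^\alpha\partial_\zeta^\beta\varphi|\leq C_{\alpha\beta}r^b$ for all $\alpha,\beta$. We fix a cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and we set
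$$D=\rho\partial_\rho,\qquad\Delta=\partial_t^2+\partial_\rho^2+\rho^{-1}\partial_\rho+\Delta_\zeta.$$

\subsection{The scalar equation}
For $\hat y=y/\rho$, the $SU(2)$-connection $\frac12(1+u)\hat y^{-1}d\hat y$ satisfies
\begin{equation}\label{curv}
|F|^2=c_0\big(\rho^{-2}|\nabla u|^2+\rho^{-4}(1-u^2)^2\big).
\end{equation}
The corresponding Euler--Lagrange equation is
\begin{equation}\label{equ}
\rho^2\Delta u+2u(1-u^2)=0.
\end{equation}
If $u=\tanh\psi$, we denote the connection by $A_\psi$. The left side of \eqref{equ} is then $\rho^2(1-u^2)E(\psi)$, where
$$E(\psi)=\Delta\psi-2\tanh\psi\,\big(|\nabla\psi|^2-\rho^{-2}\big).$$
We say that $\psi$ is \emph{regular} on an open set if it is smooth off the axis, and equals $\pm\log\rho$ plus a smooth function near each point of the axis. Then $E(\psi)$ is smooth. Moreover $A_\psi$ is smooth near the axis where $u=-1$, and it becomes smooth after the gauge transformation $\hat y^{-1}$ where $u=1$.

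One extra dimension lets us add a drift to the equation.

\begin{lemma}\label{drift}
Let $\BB$ be a smooth vectorfield in the variables $(X,\zeta)$, invariant under rotations of $y$ and without $y$-components. Let $\mathbf b$ be the dual $1$-form, and let $x_0$ be a new variable. For $\psi$ regular and independent of $x_0$, the connection $A_\psi$ is Yang--Mills for
$$g_{\BB}=|dX|^2+|d\zeta|^2+(dx_0-x_0\mathbf b)^2$$
if and only if
\begin{equation}\label{eqdrift}
E(\psi)+\BB\cdot\nabla\psi=0.
\end{equation}
\end{lemma}
\begin{proof}
By Schur's lemma, the $Sp(1)\times Sp(1)$-equivariant $\mathfrak{su}(2)$-valued $1$-forms on $\{\rho>0\}$ are the multiples of $\hat y^{-1}d\hat y$ by invariant functions. Since $d_A^*F_A$ is equivariant, it suffices to vary $u$. We have $\det g_\BB=1$ and $|du|^2=(\partial_0u)^2+|\nabla u+x_0\BB\,\partial_0u|^2$. The energy is a multiple of
$$\int\big(\rho|du|^2+\rho^{-1}(1-u^2)^2\big)\,d\rho\,dt\,d\zeta\,dx_0.$$
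When $\partial_0u=0$, the only new term in its Euler--Lagrange equation is $\partial_0(\rho\,x_0\BB\cdot\nabla u)=\rho\,\BB\cdot\nabla u$.
\end{proof}

\subsection{Cones and their forces}
The function $\psi_0=\operatorname{artanh}(t/r)=\log((r+t)/\rho)$ satisfies $\Delta\psi_0=0$, $|\nabla\psi_0|=1/\rho$ and $r\partial_t\psi_0=1$. Hence $\pm(\psi_0+s)$ solves $E=0$ for every $s\in\R$. These solutions are cones over unit instantons or anti-instantons on $S^4$.

By \eqref{curv}, the energy on $S^4$ is distributed as $\frac34\operatorname{sech}^4(\psi_0+s)\,d\psi_0$. Its barycenter is therefore $-\ff(s)\partial_t$, where
$$\ff(s)=\frac34\int_\R\operatorname{sech}^4\sigma\,\tanh(s-\sigma)\,d\sigma.$$
The function $\ff$ is odd, $\ff'>0$, and $\ff(\pm\infty)=\pm1$.

Set $(m_1,m_2,m_3,m_4)=(1,1,2,2)$. For a quadruple $\psi=(\psi_1,\dots,\psi_4)$ we call $A_\psi$ the $G$-connection in which $A_{\psi_a}$ occurs $m_a$ times.

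\begin{lemma}\label{balance}
Let $\Sigma=\{y=0,\ t=q(\zeta)\}$ be a smooth graph on which $\BB=0$, and set
$$\kappa=(1+|\nabla q|^2)^{1/2},\qquad X'=\big((t-q)/\kappa,\ y\big).$$
Suppose that each $\psi_a$ is regular and solves \eqref{eqdrift} off $\Sigma$. Suppose that along $\Sigma$ it is either regular, or singular of the form $\pm(\psi_0(X')+s_a(\zeta))+O_*(|X'|^{1/2})$. If
\begin{equation}\label{force}
\sum_{a\ \mathrm{singular}}m_a\ff(s_a)=0,
\end{equation}
then $A_\psi$ is stationary near $\Sigma$. If some component is singular, then $\Sigma\subset\Sing(A_\psi)$.
\end{lemma}
\begin{proof}
The tensor $\mathsf T$ is divergence free off $\Sigma$ and is $O(|X'|^{-4})$. We test it against $(1-\chi(|X'|/\eta))V$ and let $\eta\to0$. In the term where the derivative falls on the cutoff, only the cones in the normal spaces of $\Sigma$ survive. For a cone, $\mathsf T(\partial_r,\cdot)=|F|^2dr$. So this term tends to a multiple of $\int_\Sigma\sum m_a\ff(s_a)\langle V,\mathbf n\rangle=0$, where $\mathbf n$ is the normal to $\Sigma$ inside the axis. The last statement holds because $|F|$ is unbounded.
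\end{proof}

\subsection{The linearized operator}
Here there are no variables $\zeta$. The linearization of $E$ is
$$L_\psi\varphi=\Delta\varphi-4u\nabla\psi\cdot\nabla\varphi-2(1-u^2)(|\nabla\psi|^2-\rho^{-2})\varphi.$$
It is symmetric for the measure $(1-u^2)^2\rho\,d\rho\,dt$. Near the axis, $-4u\nabla\psi-4\nabla\log\rho$ is smooth. Thus, if we let $y\in\R^6$, then $L_\psi$ is the Laplacian $\Delta_7$ of $\R^7$ plus smooth lower order terms.

For the cones $\pm(\psi_0+s)$, using $\sigma=\psi_0$ as the angular variable, we get
$$r^2L_s=r^2\partial_r^2+2r\partial_r+\cosh^2\sigma\,\big(\partial_\sigma^2-4\tanh(\sigma+s)\partial_\sigma\big).$$
The angular part is a weighted Laplacian on $S^6$. On invariant functions it has simple eigenvalues $-\gamma_l(\gamma_l+1)$, with $0=\gamma_0<\gamma_1<\dots$, and eigenfunctions $e_l$. The \emph{indicial roots} are the numbers $\gamma_l$ and $-1-\gamma_l$. By Sturm's theorem, $e_1$ and $e_2$ have no common zero on $S^6$.

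Without the factor $\cosh^2\sigma\geq1$, the first nonzero eigenvalue would be $-3$, with eigenfunction $\sinh(\sigma+s)$. By min-max, $\gamma_1(\gamma_1+1)\geq3$, and so
\begin{equation}\label{gap}
\gamma_1>1.3\quad\text{for every }s.
\end{equation}

We use the following standard fact \cite{MP,LM}. If $b$ is not an indicial root, then $r^2L_s$ is an isomorphism $r^bC^{j+2,1/2}\to r^bC^{j,1/2}$ between the scale invariant H\"older spaces of invariant functions on $\R^7\setminus\{0\}$, for every $j$. A Neumann series and interior estimates then give:

\begin{lemma}\label{local}
Suppose that $\psi=\pm(\psi_0+s)+O_*(r^{1/2})$ near $0$, and that $b$ is not an indicial root. Then $r^2L_\psi$ has a continuous linear right inverse on $O_*(r^b)$ in some neighborhood of $0$. The same holds near infinity if $\psi=\pm(\psi_0+s)+O_*(r^{-1/2})$.
\end{lemma}

\section{Balanced chains of dipoles}\label{chains}
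\subsection{Chains and their deformations}
\begin{definition}
A \textbf{chain} consists of points $p_0<\dots<p_k$ of the axis of $\R^5$ and a quadruple $\Psi$ with the following properties.
\begin{enumerate}
\item At each $p_i$ exactly two components are singular. They have the form
$$\Psi_a=\sigma_{a,i}\big(\psi_0(X-p_i)+s_{a,i}\big)+O_*(|X-p_i|^{1/2}),\qquad\sigma_{a,i}=\pm1,$$
and their parameters satisfy \eqref{force}.
\item Away from its singular points, $\Psi_a$ is regular and $E(\Psi_a)=0$.
\item At infinity, $\Psi_a=\psi_0+s_a+O_*(r^{-1/2})$.
\end{enumerate}
\end{definition}
By Lemma \ref{balance}, $A_\Psi$ is stationary. Testing $\mathsf T$ against $\chi(r/R)\partial_t$ and letting $R\to\infty$, we find that the parameter at infinity $s=(s_1,\dots,s_4)$ also satisfies \eqref{force}.

Let $d$ be a smooth positive function on $\R^5\setminus\{p_i\}$, equal to $|X-p_i|$ near each $p_i$ and to $r$ near infinity. Define $d_a$ in the same way, using only the singular points of $\Psi_a$. Let $\mathcal Y^N$ be the Fr\'echet space of quadruples $\varphi$ with
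$$|(d_a\nabla)^\alpha\varphi_a|\leq C_\alpha\langle X\rangle^N\min(1,d_a)^{1/2},\qquad\langle X\rangle=(1+r^2)^{1/2}.$$
We write $W=(\varphi,c,\tau)$ for the elements of $\mathcal X^N=\mathcal Y^N\times\R^{k+1}\times\R^{k+1}$. Here $c$ changes the cones and $\tau$ moves the points, as follows.

Let $\chi_i$ be cutoffs with small disjoint supports, equal to $1$ near $p_i$. Let $c_i\mapsto S_i(c_i)\in\R^4$ be a regular parameterization, with $S_i(0)=0$, of the curve of vectors $S$ such that $S_a=0$ for the components regular at $p_i$, and the parameters $s_{a,i}+\sigma_{a,i}S_a$ satisfy \eqref{force}. We deform $\Psi$ into
$$\Big(\Psi+\varphi+\sum\chi_iS_i(c_i)\Big)\circ\Theta_\tau^{-1},\qquad\Theta_\tau(X)=X+\sum\tau_i\chi_i(X)\partial_t.$$
The linearization of $d_a^2E$ along these deformations is $\mathcal D:\mathcal X^N\to\mathcal Y^N$,
$$(\mathcal DW)_a=d_a^2L_{\Psi_a}\Big(\widehat W_a-\sum\tau_i\chi_i\partial_t\Psi_a\Big),\qquad\widehat W=\varphi+\sum c_i\chi_iS_i'(0).$$
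We call the chain \emph{nondegenerate} if $\mathcal D$ has a continuous linear right inverse for every $N\geq1/2$ which is not an indicial root of any of the four cones at infinity.

\begin{proposition}\label{exist}
Let $s^*=(0,0,\ff^{-1}(\frac12),-\ff^{-1}(\frac12))$. For every $k\geq3$ there are nondegenerate chains with $k+1$ points whose parameter at infinity is arbitrarily close to $s^*$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{flat}]
Take $A=A_\Psi$, with $k=j-1$. At infinity it is asymptotic to six cones over unit instantons, so $r^{-1}\int_{B_r(x)}|F_A|^2\to48\pi^2$. This ratio is nondecreasing by Price's monotonicity formula \cite{Pr}.
\end{proof}

The rest of the section proves Proposition \ref{exist}. We fix $k$, then choose $R$ large, and finally take $\eps\leq\eps(R)$. Constants may depend on $k$, but not on $R$ or $\eps$.

\subsection{The approximate solution}
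The function $\lambda_*(t)=\sqrt t\,\sin(\nu\log t)$, with $\nu=\sqrt{11}/2$, solves \eqref{ode}. Let $t_0=0$, let $t_i=\exp(\pi i/\nu)$ for $1\leq i\leq k$, and put $r_i=|X-t_i|$. On $[t_1,t_k]$ the function $\ell=|\lambda_*|$ is comparable to the distance from the points $t_i$. For $1\leq i<k$, we assign the interval $J_i=(t_i,t_{i+1})$ to the component $a=1$ if $i$ is odd, and to $a=2$ if $i$ is even. The cutoffs $\chi_i$ are now centered at $t_i$, and are independent of $\rho$ for small $\rho$.

Let $\omega=(r+\sum_{i=0}^kr_i^{-1})^{-1/2}$. For $j=0,2$, let $H^j$ be the space of functions on the half plane $\{(t,\rho):\rho>0\}$ with finite norm
$$\|v\|_j=\sup_P\ \omega(P)^{-1}\|v\|_{W^{j,2}(\mathsf B(P))}.$$
Here $\mathsf B(P)$ is the unit ball about $P$, and both the ball and the norm refer to the metric $\rho^{-2}(dt^2+d\rho^2)$. In particular $|v|\leq C\|v\|_2\,\omega$. For functions on $\bigcup J_i$ we set
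$$\|g\|_*=\sup_t\ \ell(t)^{-1/2}\Big(\frac1{\eps\ell(t)}\int_{|t'-t|<\eps\ell(t)}|g|^2dt'\Big)^{1/2}.$$

Our parameters are $\pp=(h,\tau,s_1,s_2)$, where $h$ is continuous on $[t_1,t_k]$ and $\tau_0=0$. The norm is
$$\|\pp\|=\sup|h|+\|\ell h'\|_*+\|\ell^2h''\|_*+|\tau|+|s_1|+|s_2|,$$
with derivatives taken on each $J_i$. Note that $|h'|\leq C\|\pp\|\ell^{-1/2}$.

Let $\bar h_i$ be the affine function which agrees with $h$ at the ends of $J_i$. We put $h_i=\bar h_i+\chi(\rho/\ell)(h-\bar h_i)$ for $t\in J_i$, and $h_i=\bar h_i$ otherwise. Let $K_i$ be the product of
$$\Big(\frac{\lambda_*(t)\,(r_i+t-t_i)(r_{i+1}+t_{i+1}-t)}{4\rho\,(t-t_i)(t_{i+1}-t)}\Big)^2$$
with a cutoff equal to $1$ near the segment $\bar J_i$ and supported close to it. With one more unknown $s_a'$, we define for $a=1,2$
\begin{equation}\label{ansatz}
U_a=\frac{1-w_a}{1+w_a},\qquad w_a=e^{-2(\psi_0\circ\Theta_\tau+s_a+s_a'\chi_0)}+\eps^2\sum_{J_i\text{ assigned to }a}K_ie^{2h_i}.
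\end{equation}
Near an endpoint $t_j$ of $J_i$ we have
\begin{equation}\label{ends}
\eps^2K_ie^{2h_i}=\eps_j^2\,e^{\pm2\psi_0(X-t_j)}\big(1+O(r_j^{1/2})\big),\qquad\eps_j=\tfrac12\eps|\lambda_*'(t_j)|e^{h(t_j)},
\end{equation}
with the sign $+$ at the left end. So $U_a$ is asymptotic to a cone with parameter $\log\eps_j$ at a left end, and $-\log\eps_j$ at a right end. Since $h$ is continuous and $\ff$ is odd, \emph{condition \eqref{force} holds automatically at $t_2,\dots,t_{k-1}$.}

We work in the coordinates pulled back by $\Theta_\tau$, and we drop the index $a$ where possible. Let $\mathcal F(\pp,v,s')$ be the pulled back left side of \eqref{equ} for $u=U+v$. This expression extends holomorphically to small complex $(\pp,v,s')$.

Near the axis $\Theta_\tau$ acts as $t\mapsto\tilde t$, and dots denote derivatives in $\tilde t$. On the intervals assigned to $a$ we set
$$\lambda=\lambda_*e^h,\qquad\xi=\frac{\eps^2\lambda^2}{\rho^2},\qquad\Phi=\frac{\chi(\rho/(R\eps\ell))}{(1+\xi)^2},\qquad\Pi v(t)=\int_0^\infty v\,\Phi\,\frac{d\rho}\rho,$$
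$$\mathcal G(\pp)=\lambda\big(\ddot\lambda+3e^{-2s_a}\tilde t^{-2}\lambda\big).$$
Over the rest of the axis we put $\Phi=0$.

\begin{lemma}\label{error}
For complex $\pp$ in a fixed small ball,
$$\|\mathcal F(\pp,0,0)\|_0\leq C\eps^2,\qquad\Big\|\int\mathcal F(\pp,0,0)\,\xi\Phi\,\frac{d\rho}\rho+\frac23\eps^2\mathcal G(\pp)\Big\|_*\leq C\eps^2R^{-2}.$$
\end{lemma}
\begin{proof}
We have $\mathcal F(\pp,0,0)=-2(1+w)^{-3}Q(w)$, where, with the pulled back operators,
$$Q(w)=(1+w)(\rho^2\Delta w-4w)-2(\rho^2|\nabla w|^2-4w^2).$$
The operator $Q$ vanishes on the first summand in \eqref{ansatz}, and on constant multiples of $e^{\pm2\psi_0(X-t_j)}$. So near $t_j$ the only nonzero terms are the products of the two summands, and the terms where a derivative falls on the last factor in \eqref{ends}. All of these gain a factor $r_j^{1/2}$.

Outside the regions $\{t\in J_i,\ \rho\leq c\ell\}$, the second summand is $O(\eps^2)$ with its scale invariant derivatives, and it has compact support. The first estimate follows there.

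Inside such a region,
$$w=\xi+\beta\rho^2+\eps^2\mu(t)+O(\rho^4+\eps^2\rho^2/\ell^2),\qquad\beta=\tfrac14e^{-2s_a}\tilde t^{-2},$$
and $2\mu-\dot\lambda^2=O(\ell^{1/2})$ by \eqref{ends}. Since $D\xi=-2\xi$, the terms of $Q$ involving only $\xi$ and its $\rho$-derivatives cancel. What remains is
\begin{align*}
Q(w)={}&\eps^2\big[32\beta\lambda^2+2(1+\xi)\lambda\ddot\lambda+(4\mu-2\dot\lambda^2)(3\xi-1)\big]\\
&+O\big(\eps^2(1+|\xi|)(\eps^2+\rho^2/\ell^2)(\ell^{1/2}+\ell^2|h''|)\big).
\end{align*}
Hence $|\mathcal F|\leq C\eps^2(1+|\xi|)^{-2}(\ell^{1/2}+\ell^2|h''|)$. Averaging $|h''|^2$ on an interval of length $\rho<\eps\ell$ costs at most a factor $C\eps\ell/\rho$, which the power of $1+|\xi|$ absorbs. This proves the first estimate.

For the second one we use $|\xi\,d\rho/\rho|=\frac12|d\xi|$ and
$$\int_0^\infty\frac{d\xi}{(1+\xi)^5}=\frac14,\qquad\int_0^\infty\frac{d\xi}{(1+\xi)^4}=\frac13,\qquad\int_0^\infty\frac{3\xi-1}{(1+\xi)^5}\,d\xi=0.$$
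These integrals are unchanged along nearby complex rays. The cutoff in $\Phi$ changes them by $O(R^{-2})$, and the remainder contributes $O(\eps^4R^2)$.
\end{proof}

\subsection{A uniform linear estimate}
Put $u_0=t/r$, $v_0=\chi_0\rho^2/r^2$ and $\mathcal L_0=\rho^2\Delta-4+6\rho^2/r^2$. At $\pp=0$ consider the operators $H^2\times\R\to H^0$ given by
$$\mathcal M_\theta(v,s')=\mathcal L_0(v+s'v_0)+\theta\big[6(u_0^2-U^2)v-\Phi\,\Pi v\big],\qquad0\leq\theta\leq1.$$
Thus $\mathcal M_1$ is the derivative of $\mathcal F-\Phi\,\Pi v$ in $(v,s')$ at zero.

\begin{lemma}\label{linear}
For $R$ large and $\eps\leq\eps(R)$, the operator $\mathcal M_1$ is invertible and $\|\mathcal M_1^{-1}\|\leq CR^{1/2}$.
\end{lemma}
\begin{proof}
\textbf{Step 1: $\mathcal M_0$ is invertible.} The function $\omega^{-2}$ satisfies $\Delta\omega^{-2}\geq0$ and $\rho|\nabla\omega^{-2}|\leq\omega^{-2}$. Hence $(\rho^2\Delta-4)\omega\leq-3\omega$. Solving locally reduces a source in $H^0$ to one bounded pointwise by $C\omega$, to which the maximum principle applies. The supersolution $\rho^{-1}+r$ gives uniqueness of bounded solutions. Therefore $\rho^2\Delta-4:H^2\to H^0$ is an isomorphism. The same is true with $\omega$ replaced by $1$.

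Given $f\in H^0$, let $v_1=(\rho^2\Delta-4)^{-1}f$. Introduce an angle $\vartheta$ around the axis in $\R^3$. Then $\mathcal L_0(v_1+v_2)=f$ is equivalent to
$$(r^2\Delta_{\R^3}+6)(v_2e^{2\mathrm i\vartheta})=-6v_1e^{2\mathrm i\vartheta}.$$
Only spherical harmonics of degree $l\geq2$ occur. The indicial roots are $0$ and $-1$ for $l=2$, and they lie outside $(-3,2)$ for $l\geq3$. The source is $O(\min(r,r^{-1})^{1/2})$. Separation of variables gives a unique solution such that $v_2-s'v_0$ obeys the same bound in $L^2(S^2)$ for some $s'$. By interior estimates the bound holds in the scale invariant $C^1$ norm. Since $v_2-s'v_0$ vanishes on the axis, it is $O(\omega)$. Bounded solutions extend across the axis, so this also proves injectivity.

\textbf{Step 2: the model operator.} Rescale about a point of $J_i$ by the factor $\eps\ell$. As $\eps\to0$, uniformly in the point, $\mathcal M_\theta$ converges to
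$$\mathcal M_\theta^\infty v=\rho^2v_{tt}+D^2v-4v+\theta(Vv-\Phi_R\Pi_Rv),$$
where $V=24\rho^2(1+\rho^2)^{-2}$, $\Phi_R=(1+\rho^{-2})^{-2}\chi(\rho/R)$ and $\Pi_Rv=\int v\Phi_R\,d\rho/\rho$. In this step the norms have weight $1$.

The operator $-D^2+4-V$ is nonnegative on $L^2(d\rho/\rho)$, and its kernel is spanned by the positive function $V$. Since $\rho^{\pm3/2}$ are strict supersolutions of $\rho^2\Delta-4$, a bounded solution of $(\rho^2\Delta-4+\theta V)v=g$ satisfies
\begin{equation}\label{decay}
|v|\leq C\|g\|_0+C\sup|v|\,\min(\rho,\rho^{-1})^{3/2}.
\end{equation}

We claim that a bounded solution of $\mathcal M_\theta^\infty v=0$ vanishes. The same barriers give $v=O(\min(\rho,\rho^{-1})^{3/2})$, so $I(t)=\frac12\int\rho^2v^2\,d\rho/\rho$ is bounded. Moreover
$$I''=\int\big(\rho^2v_t^2+(Dv)^2+(4-\theta V)v^2\big)\frac{d\rho}\rho+\theta(\Pi_Rv)^2\geq0.$$
Thus $I$ is constant. For $\theta<1$ this gives $v=0$. For $\theta=1$ it shows that $v$ is a multiple of $V$ with $\Pi_Rv=0$, so again $v=0$. The argument also applies to bounded solutions of $(\rho^2\Delta-4+V)v=0$ with $\Pi_\infty v=0$.

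Next, let $v$ be bounded and $\mathcal M_1^\infty v=f$. We claim that for large $R$
\begin{equation}\label{model}
\sup|v|+\sup|\Pi_Rv|\leq CR^{1/2}\|f\|_0.
\end{equation}
Integrating the equation against $\rho^{-2}\Phi_R=V\chi(\rho/R)/24$ gives
$$(\Pi_Rv)''-c_R\Pi_Rv=\int f\rho^{-2}\Phi_R\frac{d\rho}\rho+O(R^{-2}\sup|v|),\qquad c_R\to\tfrac16.$$
Hence $|\Pi_Rv|\leq C\|f\|_0+CR^{-2}\sup|v|$. If \eqref{model} failed, we would have solutions with $R\to\infty$, $\sup|v|=1$ and $\|f\|_0\leq R^{-1/2}$. Then $|\Pi_Rv|\leq CR^{-1/2}$, and \eqref{decay} gives
$$|v|\leq CR^{-1/2}+C\min(\rho,\rho^{-1})^{3/2}.$$
After translations in $t$, a subsequence converges to a nonzero bounded solution of $(\rho^2\Delta-4+V)v=0$. It has $\Pi_\infty v=0$, because $R^{-1/2}\log R\to0$. This is a contradiction.

\textbf{Step 3: conclusion.} Outside the core $\mathcal C=\{\eta\leq\xi\leq\eta^{-1}\}$ we have $|u_0^2-U^2|\leq C\eta$ for small $\eps$. Fix $\eta$ small. By Step 1, the equation $\mathcal M_\theta(v,s')=f$ implies
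\begin{equation}\label{outer}
\|v\|_2+|s'|\leq C\Big(\|f\|_0+\sup_{\mathcal C}\frac{|v|}\omega+\sup_t\frac{|\Pi v(t)|}{\omega(t,0)}\Big).
\end{equation}

Fix $R$. Suppose that $\eps\to0$, that the left side equals $1$, and that $\|f\|_0\to0$. Rescale about points where the suprema are almost attained, dividing $v$ by the value of $\omega$. The limits are bounded solutions of $\mathcal M_\theta^\infty v=0$, so they vanish. This contradicts \eqref{outer}. We therefore have an a priori estimate which is uniform in $\theta$ and in small $\eps$, and $\mathcal M_1$ is invertible by the continuity method.

Finally take $\theta=1$ and $\|f\|_0=1$, and rescale in the same way. By \eqref{model}, both suprema in \eqref{outer} have upper limit at most $CR^{1/2}$ as $\eps\to0$.
\end{proof}

\subsection{Existence and nondegeneracy}
\begin{proof}[Proof of Proposition \ref{exist}]
\textbf{Step 1: the projected equation.} In order to obtain nondegeneracy as well, we allow a source $f=(f_1,f_2)$. Let $\pp$ and $f$ be complex, with $\|\pp\|\leq R^{-2/3}$ and $\|f\|_0\leq\eps^2R^{-2}$. For $a=1,2$ we solve
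\begin{equation}\label{proj}
\mathcal F(\pp,v,s')=f+\Phi\,\Pi v.
\end{equation}
The derivative of this equation in $(v,s')$ differs from $\mathcal M_1$ by $O(\|\pp\|\log R+\|v\|_2+|s'|)$. By Lemmas \ref{error} and \ref{linear}, the contraction principle gives a solution, holomorphic in $(\pp,f)$, with
\begin{equation}\label{size}
\|v\|_2+|s'|\leq CR^{1/2}\eps^2.
\end{equation}

We integrate \eqref{proj} against $\xi\Phi\,d\rho/\rho$ and estimate the terms in the norm $\|\cdot\|_*$.
\begin{itemize}
\item Since $\rho^2\xi=\eps^2\lambda^2$, the term $\rho^2\ddot v$ gives $\eps^2\lambda^2\partial_{\tilde t}^2\Pi v$. The commutator terms, where a derivative falls on $\Phi$, are $O(\eps\|v\|_2)$.
\item On the support of $\Phi$ we have $2-6U^2=-4+24\xi(1+\xi)^{-2}+O(\eps^2R^2)$. The operator $D^2-4+24\xi(1+\xi)^{-2}$ annihilates $\xi(1+\xi)^{-2}$. So $D^2v+(2-6U^2)v$ contributes $O(R^{-2}\|v\|_2)$.
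\item The nonlinear terms contribute $O(\|v\|_2^2)$, and $f$ contributes $O(\|f\|_0)$.
\end{itemize}
With Lemma \ref{error} and \eqref{size}, we obtain on each $J_i$
\begin{equation}\label{reduced}
\eps^2\lambda^2\partial_{\tilde t}^2\Pi v-\Big(\int\xi\Phi^2\frac{d\rho}\rho\Big)\Pi v=\frac23\eps^2\big(\mathcal G(\pp)+\mathcal R(\pp,f)\big),\qquad\|\mathcal R\|_*\leq CR^{-3/2}.
\end{equation}
The map $\mathcal R$ is holomorphic. By Cauchy's estimate, the $\pp$-derivatives of $\mathcal R$ and of $s'_a$ are $O(R^{-5/6})$ for $\|\pp\|\leq\frac12R^{-2/3}$.

\textbf{Step 2: the reduced equation.} We now solve
\begin{equation}\label{system}
\mathcal G(\pp)+\mathcal R(\pp,f)=0,\qquad s_a+s_a'(\pp,f)=0\quad(a=1,2).
\end{equation}
The map $\mathcal G$ is holomorphic and bounded on a fixed ball, and $\mathcal G(0)=0$. With $\hat\tau=\sum\tau_i\chi_i(t,0)$, its derivative at zero is
$$\pp\mapsto\lambda_*(\Lambda''+3t^{-2}\Lambda)-6s_at^{-2}\lambda_*^2,\qquad\Lambda=\lambda_*h-\hat\tau\lambda_*'.$$

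Let us prescribe $s_1,s_2$ and a value $g$ of this derivative. The function $g/\lambda_*$ is $O(\ell^{-1/2})$ on average, hence integrable. So we can solve the resulting linear ODE for $\Lambda\in C^1([t_1,t_k])$ with zero Cauchy data at $t_1$. We put
$$\tau_i=-\Lambda(t_i)/\lambda_*'(t_i),\qquad h=(\Lambda+\hat\tau\lambda_*')/\lambda_*.$$
Then $h$ is continuous. The function $\lambda_*^2h'$ vanishes at each $t_i$, and its derivative is bounded in $\|\cdot\|_*$. It follows that $\|\pp\|\leq C(\|g\|_*+|s_1|+|s_2|)$.

Thus the linear part of \eqref{system} has a uniformly bounded right inverse. On its range, a second contraction gives a solution $\pp(f)=O(R^{-3/2})$, which is holomorphic in $f$ and real for real $f$. For real $f$, the function $\Pi v$ solves the homogeneous equation \eqref{reduced} and tends to $0$ at both ends of $J_i$. It vanishes by the maximum principle. So $u_a=(U_a+v_a)\circ\Theta_\tau^{-1}$ solves \eqref{equ} with source $f_a\circ\Theta_\tau^{-1}$.

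\textbf{Step 3: the chain.} Take $f=0$ and $p_i=t_i+\tau_i$. Consider a point of the axis other than $0$ and the ends of the dipoles of $u=u_a$. Near it $u$ is close to $\pm1$, say to $1$, and
$$\rho^2\Delta(1-u)=2u(1+u)(1-u).$$
Comparison with multiples of $\rho^{3/2}+(t-t')^2+\eta\rho^{-1}$, where $\eta\to0$, gives $1-u=O(\rho^{3/2})$. Then $g=(1-u)/\rho^2$ solves $\Delta_7g=-2(u+2)g^2$ across the axis. The right side is in $L^q$ for $q<6$, so $g$ is smooth.

Near $0$, near the ends of the dipoles and near infinity, $u$ differs from the corresponding cone $u_c$ by $O(\omega)$. We apply the same argument to the linear equation for $u-u_c$ on rescaled dyadic annuli. It shows that $(u-u_c)/(1-u_c^2)$ is $O(\omega)$ with all scale invariant derivatives. The strong maximum principle now gives $|u|<1$ off the axis, and $g>0$ on it. Hence $\Psi_a=\operatorname{artanh}u_a$ is regular away from these points and has the required expansions.

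At $p_0=0$ both cone parameters are $s_a+s_a'=0$. At $p_2,\dots,p_{k-1}$ we have already checked \eqref{force}. We define $\Psi_3=\psi_0(X-p_1)+s_3$ and $\Psi_4=\psi_0(X-p_k)+s_4$, where
$$2\ff(s_3)=-\ff(\log\eps_1),\qquad2\ff(s_4)=\ff(\log\eps_k).$$
Then \eqref{force} holds at $p_1$ and $p_k$, and $\Psi$ is a chain. As $\eps\to0$ we have $\ff(\log\eps_j)\to-1$, and $s_1,s_2\to0$ by \eqref{size}. Thus $s\to s^*$.

\textbf{Step 4: nondegeneracy.} By Lemma \ref{local} and \eqref{gap}, we can solve $\mathcal DW=g$ for each component near its singular points and near infinity. We may therefore assume that $g_a$ is supported in a fixed compact set on which $\Psi_a$ is regular.

The components $3$ and $4$ are exact cones. For them we use the inverse on $O_*(r^{1/2})$, with $c=\tau=0$.

For the components $1$ and $2$ we differentiate the solution of Step 2 at $f=0$, in the direction
$$\big(\rho^2(1-u_a^2)d_a^{-2}g_a\big)\circ\Theta_\tau\in H^0.$$
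We vary $\Psi_3$ and $\Psi_4$ by the formulas of Step 3. This gives a solution of the linearized equation. It is the sum of a displacement of the points, a variation of the cone parameters preserving \eqref{force}, and a remainder which is $O(\omega)$ in the variable $u$. The regularity argument of Step 3 shows that it defines an element of $\mathcal X^0$, depending continuously and linearly on $g$.
\end{proof}

\section{Jacobi fields of a chain}\label{jacobi}
Fix a nondegenerate chain. A \emph{Jacobi field} is an element $J\in\bigcup_N\mathcal X^N$ with $\mathcal DJ=0$. Both $\widehat J$ and $d\,\partial_t\Psi$ are continuous maps $\R^5\to\R^4$.

\begin{lemma}\label{span}
There are Jacobi fields $J_l\in\mathcal X^{N_l}$, with $N_l\geq1$ and $l=1,\dots,14$, such that the $4\times15$ matrix with columns $\langle X\rangle^{-N_l}\widehat J_l$ and $d\,\partial_t\Psi$ has its four singular values bounded below on $\R^5$.
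\end{lemma}
\begin{proof}
For each $a$ and for $l=1,2$, take the homogeneous solution $r^{\gamma_l}e_l$ of the $a$-th cone at infinity. Place it in the component $a$ and cut it off on a large ball. Its image under $\mathcal D$ is in $\mathcal Y^{\gamma_l-1/2}$, so it can be corrected to a Jacobi field by an element of $\mathcal X^{\gamma_l-1/4}$. Since $e_1$ and $e_2$ have no common zero, these eight fields give the lower bound outside a compact set $K$.

At $p_i$, the values $\widehat W(p_i)$ of all $W\in\mathcal X^N$ form the hyperplane
$$\mathcal P_i=\Big\{\mathbf v\in\R^4:\sum_{a\ \mathrm{singular}}m_a\ff'(s_{a,i})\sigma_{a,i}\mathbf v_a=0\Big\}.$$
The singular components of $d\,\partial_t\Psi(p_i)$ are $\sigma_{a,i}$, so this vector is transverse to $\mathcal P_i$. We claim that the values of the Jacobi fields at a point $X_0$ span $\mathcal P_i$ if $X_0=p_i$, and span $\R^4$ otherwise.

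Let $\mathbf n\in\R^4$ be orthogonal to all these values. Then $\Gamma(\mathcal DW)=\mathbf n\cdot\widehat W(X_0)$ defines a linear functional, continuous on every $\mathcal Y^N$. Away from the points $p_i$ and the orbit of $X_0$, it is represented by smooth solutions $\Gamma_a$ of $L_{\Psi_a}\Gamma_a=0$, because $L_{\Psi_a}$ is symmetric. By continuity on every $\mathcal Y^N$ and interior estimates, $\Gamma_a$ decays faster than any power of $r$.

The function $v=(1-u_a^2)\Gamma_ae^{2\mathrm i\vartheta}$ on $\R^3$ solves
$$\Delta_{\R^3}v+6(1-u_a^2)\rho^{-2}v=0,$$
and the potential is $O(r^{-2})$ at infinity. A solution of $|\Delta v|\leq Cr^{-2}|v|$ which vanishes to infinite order at the origin vanishes near it \cite{Pan}. After a Kelvin transform, this shows that $\Gamma_a=0$ near infinity. By unique continuation, $\Gamma_a=0$ away from the points $p_i$ and the orbit of $X_0$.

Now let $\mathbf v\in\R^4$, with $\mathbf v\in\mathcal P_i$ if $X_0=p_i$. There is $W$ supported near the orbit of $X_0$, with $\widehat W(X_0)=\mathbf v$ and $\mathcal DW=0$ in a smaller neighborhood. For a regular component we cut off a multiple of a positive local solution. For a singular one we correct a constant by Lemma \ref{local}. Then $\mathbf n\cdot\mathbf v=\Gamma(\mathcal DW)=0$, which proves the claim.

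By compactness there is a finite dimensional space $\mathcal V$ of Jacobi fields whose values, together with $d\,\partial_t\Psi$, span $\R^4$ at every point of $K$. Consider the triples $(t,\rho,\mathbf n)$ with $(t,\rho)\neq p_i$ and $|\mathbf n|=1$, for which $J\mapsto\mathbf n\cdot\widehat J(t,\rho)$ is nonzero on $\mathcal V$. They form a manifold of dimension $5$, and each of them annihilates a subspace of codimension $6$ in $\mathcal V^6$. So almost every sextuple is annihilated by none of them. Almost every sextuple also spans each $\mathcal P_i$. Such a sextuple gives rank $4$ on all of $K$, and the lower bound follows by continuity.
\end{proof}

\section{Opening a singular plane into chains}\label{opening}
From now on $\zeta=(x,z)\in[-1,1]\times[-1,1]^{22}$. Together with $X$ and the variable $x_0$ of Lemma \ref{drift}, this makes $29$ variables. We split $z$ into eight variables $z_{a,l}$, with $1\leq a\leq4$ and $l=1,2$, and fourteen variables $z_1,\dots,z_{14}$.

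We will first solve $E(\psi_a)=0$ up to errors which vanish to infinite order on the singular set. The dependence on $z$ makes the four gradients $\nabla\psi_a$ linearly independent, so \eqref{eqdrift} can then be solved algebraically for $\BB$.

\subsection{Asymptotic summation}\label{summ}
We use Borel's procedure three times, in the following setting. There is a decreasing family of Fr\'echet spaces $\mathcal S^N$, $N\geq N_0>0$, whose elements vanish to order $N$ in a small quantity $\varrho$. We put $\mathcal S^\infty=\bigcap\mathcal S^N$. There are an error map $\mathbf e$ with $\mathbf e(0)\in\mathcal S^{N_0}$ and a linear operator $\mathcal A$ preserving each $\mathcal S^N$, such that:
\begin{itemize}
\item[(A)] $\mathbf e(W+W')-\mathbf e(W)-\mathcal AW'\in\mathcal S^{N+1/2}$ for $W\in\mathcal S^{N_0}$ and $W'\in\mathcal S^N$;
\item[(B)] every element of $\mathcal S^N$ equals $\mathcal AW'$ modulo $\mathcal S^\infty$, for some $W'\in\mathcal S^{\max(N_0,N-1/8)}$.
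\end{itemize}

Then there is $W\in\mathcal S^{N_0}$ with $\mathbf e(W)\in\mathcal S^\infty$. Indeed, each correction raises the order of the error by at least $3/8$. When the $j$-th correction is introduced, we multiply it by $\chi(\varrho/\eta_j)$. This changes it by an element of $\mathcal S^\infty$. If $\eta_j$ decreases fast enough, the sum is uniformly small, and in each $\mathcal S^N$ a tail of the series converges. Property (A) then gives $\mathbf e(W)\in\mathcal S^\infty$.

We also need a refinement. Suppose that we are given finitely many $W_l\in\mathcal S^{N_l}\cap\ker\mathcal A$, and variables $z_l$ on which neither these elements nor the data of the problem depend. Then we can arrange that
\begin{equation}\label{track}
\partial_{z_l}W-W_l\in\mathcal S^{N_l+3/8}.
\end{equation}
To see this, order the $N_l$ increasingly. For each $l$ in turn, iterate until the error is in $\mathcal S^{N_l+1/2}$, and then add $z_lW_l$, cut off as above. By (A) the error stays in $\mathcal S^{N_l+1/2}$. The earlier corrections and the other inserted terms do not depend on $z_l$, and all later corrections lie in $\mathcal S^{N_l+3/8}$.

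\subsection{The unopened plane}
\begin{lemma}\label{base}
Let $s(x)$ be a smooth curve of quadruples satisfying \eqref{force}, with values close enough to $s^*$. Then there are $r_0>0$, a smooth vectorfield $\BB^\flat=O_*(r^\infty)$ with only $z$-components, and solutions
$$\psi^\flat_a=\psi_0+s_a(x)+b_a,\qquad b_a=O_*(r^{5/4}),$$
of \eqref{eqdrift} on $\{0<r\leq r_0\}$. Among the variables $z$, the function $\psi_a^\flat$ depends only on $z_{a,1}$ and $z_{a,2}$. Moreover $|\nabla_z\psi_a^\flat|\geq cr^{\bar\gamma}$ for some $c,\bar\gamma>0$.
\end{lemma}
\begin{proof}
We treat each $a$ separately. Take
$$\mathcal S^N=O_*(r^N),\qquad N_0=5/4,\qquad\mathbf e(b)=r^2E(\psi_0+s_a(x)+b),\qquad\mathcal A=r^2L_{s_a(x)}.$$
Derivatives in $\zeta$ come with a factor $r^2$, and quadratic terms gain $r^{5/4}$. So $\mathbf e(0)\in\mathcal S^2$ and (A) holds.

For (B), we choose locally in $s$ a weight in $[N-1/8,N]$ which is not an indicial root. We glue the inverses by a partition of unity in $s$, which commutes with $\mathcal A$. By \eqref{gap}, $N_0$ is never a root.

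We may assume that the roots $\gamma_l(x)$, $l=1,2$, stay at distance less than $1/100$ from their values $\gamma_l^*$ at $s^*$. Then $r^{\gamma_l(x)}e_l\in\mathcal S^{\gamma^*_l-1/100}\cap\ker\mathcal A$. Section \ref{summ} gives $E(\psi^\flat_a)=O_*(r^\infty)$ and
$$\partial_{z_{a,l}}\psi_a^\flat=r^{\gamma_l(x)}\big(e_l+O(r^{1/4})\big).$$
As $e_1$ and $e_2$ have no common zero, the lower bound follows for small $r$. The vectors $\nabla_z\psi_a^\flat$ are mutually orthogonal, so we can take
$$\BB^\flat=-\sum_aE(\psi_a^\flat)\,\frac{\nabla_z\psi_a^\flat}{|\nabla_z\psi_a^\flat|^2}.\qedhere$$
\end{proof}

\subsection{Inserting a chain}
\begin{proposition}\label{insert}
In the setting of Lemma \ref{base}, suppose that on an interval $I=(x_-,x_+)$ the curve $s(x)$ equals the parameter at infinity of a nondegenerate chain $\Psi$ with $k+1$ points. Put
$$\delta(x)=\delta_0\exp\Big(-\frac1{(x-x_-)(x_+-x)}\Big).$$
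For small $\delta_0>0$ there are a smooth vectorfield $\BB$ as in Lemma \ref{drift} and a quadruple $\psi$ on $\{r\leq r_0\}$, equal to $\BB^\flat$ and $\psi^\flat$ for $x\notin I$, with the following properties.
\begin{enumerate}
\item Over $I$, $\psi$ is singular on $k+1$ disjoint graphs $\{y=0,\ t=q_i(\zeta)\}$ with $|q_i|\leq C\delta$, along which the hypotheses of Lemma \ref{balance} hold. Away from these graphs and from $\{X=0,\ x\notin I\}$, it is regular and solves \eqref{eqdrift}.
\item As $\delta_0\to0$, we have $\BB\to\BB^\flat$ in $C^\infty$, and $\psi-\psi^\flat\to0$ in $C^\infty$ on $\{r\geq\eta\}$ for every $\eta>0$.
\item $\int_{r<\eta}|F_{A_\psi}|^2dX\leq C\eta$, with $C$ independent of $\eta$, $\zeta$ and $\delta_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
All estimates below are uniform in $\delta_0$. Note that $|\partial_x^j\delta|\leq C_j\delta|\log\delta|^{2j}$. Bounds containing $\delta^{-\eta}$ are meant to hold for every $\eta>0$.

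\textbf{Step 1: coordinates and function spaces.} Let $Z\in\R^5$ be the variable of the chain, let $Z_0$ be its axial coordinate, and put $\varrho=\delta\langle Z\rangle$. The unknown is $W=(\varphi,c,\tau)$, now depending on $\zeta$. We set $q_i=\delta(p_i+\tau_i)$ and $\kappa_i=(1+|\nabla q_i|^2)^{1/2}$, and relate $X$ to $Z$ by
$$X=\delta\Big(Z+\sum_i\chi_i(Z)\big[\tau_i+(\kappa_i-1)(Z_0-p_i)\big]\partial_t\Big).$$
Near $p_i$, the vector $\delta(Z-p_i)$ is the coordinate $X'$ of Lemma \ref{balance}.

Let $\chi_\infty(Z)$ vanish on a ball containing $0$ and the supports of the $\chi_i$, and equal $1$ outside a larger ball. We define
$$\psi=\Psi+\varphi+\sum\chi_iS_i(c_i)+\chi_\infty b,\qquad\mathbf e_a(W)=\delta^2d_a^2\big(E(\psi_a)-\chi_\infty E(\psi_a^\flat)\big).$$
Here $b=(b_a)$ is evaluated at $(X,\zeta)$, and the other functions at $(Z,\zeta)$. Condition \eqref{force} holds exactly on each graph, for every $W$.

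Let $\mathcal S^N$ be defined on $\{\varrho\leq1\}$ by the bounds
$$|(d_a\nabla_Z)^\alpha\partial_\zeta^\beta\varphi_a|\leq C\delta^{1/2-\eta}\varrho^N\min(1,d_a)^{1/2},\qquad|\partial_\zeta^\beta(c,\tau)|\leq C\delta^{1/2-\eta+N},$$
for all $\alpha,\beta$, where $\partial_\zeta$ is taken at fixed $Z$. Errors are measured like $\varphi$. In the summation procedure we cut off $c$ and $\tau$ by $\chi(\delta/\eta_j)$.

\textbf{Step 2: solving to infinite order in $\varrho$.} We check the hypotheses of Section \ref{summ} with $N_0=3/4$ and $\mathcal A=\mathcal D$.

For (B), we cut off the source in the region $\frac12\leq\varrho\leq1$, which changes it by an element of $\mathcal S^\infty$. Then we apply a right inverse of $\mathcal D$ for each fixed $\zeta$. This commutes with $\partial_\zeta$, and $\varrho^N=\delta^N\langle Z\rangle^N$. By \eqref{gap}, $3/4$ is not a root.

For the other hypotheses we write $E=E_X+E_\zeta$, where $E_\zeta(\psi)=\Delta_\zeta\psi-2u|\nabla_\zeta\psi|^2$ with derivatives at fixed $X$. Away from the points $p_i$, a $\zeta$-derivative at fixed $X$ differs from one at fixed $Z$ by a smooth vectorfield in $Z$, tangent to the axis, of size $O(\delta^{-\eta}\langle Z\rangle)$. So in $\mathbf e$ the terms coming from $E_\zeta$ carry a factor $\delta^{-\eta}\varrho^2$. Also $\kappa_i-1=O(\delta^{2-\eta})$, and the variation of $\kappa_i$ with $\tau_i$ carries the same factor.

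Near $p_i$, the derivatives in the coordinates $(X,\zeta)$ are
$$\delta\partial_t=\kappa_i^{-1}\partial_{Z_0},\qquad\delta\partial_{\zeta_j}\big|_X=-\kappa_i^{-1}(\partial_jq_i)\partial_{Z_0}+\delta\partial_{\zeta_j}\big|_Z+O(\delta^{1-\eta}d)\nabla_Z,$$
the last field being again tangent to the axis. Since $\kappa_i^{-2}(1+|\nabla q_i|^2)=1$, the terms with two factors $\partial_{Z_0}$ add up to those of the five dimensional operator $E$ in the variable $Z$. For a singular component, all remaining terms of $\mathbf e$ are $O(\delta^{2-\eta}d)$. The five dimensional operator vanishes on every cone, so its contribution to $\mathbf e$ has the factor $d^{1/2}$.

Now consider $\mathbf e(W+W')-\mathbf e(W)-\mathcal DW'$. Each of its terms is bounded by the derivatives of $W'$ times one of the following factors: $\delta^{-\eta}\varrho^2$; or $\chi_\infty b=O(\varrho^{5/4})$; or one of $W,W'$, which are $O(\delta^{1/2-\eta}\varrho^{3/4})$. Since $\delta\leq\varrho$, this proves (A).

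For bounded $Z$, the same remarks give $\mathbf e(0)=O(\delta^{5/4-\eta}d_a^{1/2})$. For large $Z$ and $W=0$ we have
$$\psi=\psi_0+s+b+b',\qquad b'=\Psi-\psi_0-s=O(\delta^{1/2}\varrho^{-1/2}).$$
Both $\psi_0+s$ and $\psi_0+s+b'$ solve $E_X=0$. Hence $\mathbf e(0)$ consists of terms containing both $b$ and $b'$, and of terms $O(\delta^{-\eta}\varrho^2)b'$. The same bounds hold for all derivatives, so $\mathbf e(0)\in\mathcal S^{3/4}$.

We apply Section \ref{summ} with $W_l=\delta^{1/2+N_l}J_l$, where the $J_l$ come from Lemma \ref{span}. We obtain $W\in\mathcal S^{3/4}$ with $\mathbf e(W)\in\mathcal S^\infty$. By \eqref{track},
\begin{equation}\label{columns}
\partial_{z_l}\psi\big|_Z=\delta^{1/2}\varrho^{N_l}\big(\langle Z\rangle^{-N_l}\widehat J_l+O(\delta^{-\eta}\varrho^{3/8})\big),\qquad l=1,\dots,14.
\end{equation}

\textbf{Step 3: solving to infinite order on the graphs.} Near $p_i$ the error is now smaller than every power of $\delta$, with all its weighted derivatives. We keep $c$ and $\tau$ fixed and correct $\varphi$ near $p_i$.

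For a singular component we apply Section \ref{summ} once more, with small quantity $d$. We use the functions which are $O_*(\delta^Md^N)$ for every $M$, with $N_0=1/2$. We let $\mathcal A$ be $d^2$ times the linearized operator of the tangent cone at $\zeta$. The computation near $p_i$ in Step 2 gives (A), and (B) holds as in Lemma \ref{base}.

For a regular component we correct the Taylor series at $p_i$ degree by degree, and sum in the same way. The only part of the linearized operator which lowers the degree by two is $\Delta_7$, and it is surjective on invariant homogeneous polynomials.

These corrections belong to $\mathcal S^\infty$, so \eqref{columns} still holds. Put $\mathbf d=\delta d$. For fixed $\zeta$, this is comparable to the distance from $X$ to the points $q_i$. The function
$$E_a':=E(\psi_a)+\chi_\infty\BB^\flat\cdot\nabla\psi_a=(\delta d_a)^{-2}\mathbf e_a+\chi_\infty\BB^\flat\cdot\nabla(\psi_a-\psi_a^\flat)$$
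now satisfies
\begin{equation}\label{small}
|\partial^\alpha_{X,\zeta}E'|\leq C_{\alpha,M}\,\delta^{1/3}\mathbf d^M\quad\text{for all }\alpha,M.
\end{equation}

\textbf{Step 4: the drift.} Let $V_0=d\,\partial_{Z_0}$, and let $V_1,\dots,V_{22}$ be the derivatives in $z$ at fixed $Z$. These vectorfields have no $y$-components. Let $\mathsf M$ be the $4\times23$ matrix $(V_j\psi_a)$. We claim that for small $\delta_0$ its least singular value is at least $c\varrho^C$.

We may assume that $\bar\gamma\geq1$, and we put $\theta_0=1/(4\bar\gamma)$. Where $\varrho\leq\delta^{\theta_0}$, the column $V_0\psi$ is uniformly close to $d\,\partial_{Z_0}\Psi$, and the error in \eqref{columns} is uniformly small. Lemma \ref{span} gives the lower bound $c\delta^{1/2}\varrho^{\max N_l}$. This suffices, because $\delta\geq\varrho^{1/\theta_0}$ in this region.

Where $\varrho\geq\delta^{\theta_0}$, we use the eight columns $\partial_{z_{a,l}}\psi=\partial_{z_{a,l}}\psi^\flat+O(\delta^{1/3})$. Their main part has least singular value at least $c\varrho^{\bar\gamma}\geq c\delta^{1/4}$, by Lemma \ref{base}. The claim follows.

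We can thus define
$$\BB=\chi_\infty\BB^\flat-\sum_j\big(\mathsf M^T(\mathsf M\mathsf M^T)^{-1}E'\big)_jV_j,$$
and \eqref{eqdrift} holds for all four components. Each derivative of $\mathsf M$, of $(\mathsf M\mathsf M^T)^{-1}$ and of the coefficients of $V_j$ is bounded by $C\delta^{-\eta}\mathbf d^{-C}$. By \eqref{small}, $\BB$ extends smoothly by zero to the graphs. All derivatives of $(1-\chi_\infty)\BB^\flat$ are smaller than every power of $\delta$. Hence
$$|\partial^\alpha(\BB-\BB^\flat)|\leq C_\alpha\delta^{1/4}.$$
The same bound holds for $\psi-\psi^\flat$ when $r$ is bounded below and $\delta$ is small. Since $\delta$ vanishes to infinite order at $x_\pm$, both differences extend smoothly by zero outside $I$. This proves (1) and (2).

Finally, \eqref{curv} gives $|F|^2\leq C\mathbf d^{-4}\leq C\sum_i|X-q_i|^{-4}$, which implies (3).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
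For $j\geq2$ let $I_j=(2^{-j},\frac32\,2^{-j})$. By Proposition \ref{exist}, we can choose nondegenerate chains with $2^j+1$ points whose parameters at infinity $s^{(j)}$ converge to $s^*$ as fast as we wish. These parameters lie on the smooth hypersurface \eqref{force}. So there is a smooth curve $s(x)$ in this hypersurface, close to $s^*$, with $s=s^{(j)}$ on $I_j$.

We apply Lemma \ref{base}, and then Proposition \ref{insert} on each $I_j$. By properties (2) and (3), we can choose $\delta_0$ on $I_j$ so small that the new graphs lie in $\{r<2^{-j}r_0\}$ and the following quantities are at most $2^{-j}$:
\begin{itemize}
\item the change of $\BB$ in $C^j$;
\item the change of $\psi$ in $C^j(\{r\geq r_0/j\})$;
\item the change of $|F|^2$ and of $\mathsf T$ in $L^1$.
\end{itemize}

Consider first the connection obtained after finitely many insertions, with the metric $g_\BB$ and $|x_0|\leq1$. By Lemmas \ref{drift} and \ref{balance}, it is stationary away from finitely many planes $\{X=0,\ x\in\partial I_j\}$. By (3), the energy in the $\eta$-neighborhood of such a plane is $O(\eta^2)$. A cutoff with gradient $O(\eta^{-1})$ therefore shows that the connection is stationary everywhere.

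Now make all the insertions. The metrics converge in $C^\infty$ and the stress tensors converge in $L^1$. The limit $A$ has finite energy, is smooth and Yang--Mills off the axis, and is stationary. The axis has codimension four, so $A$ is admissible.

Let $U$ be a neighborhood of the origin. There is $\eta>0$ such that, for all large $j$, the set $\Sing(A)\cap U$ contains $2^j+1$ disjoint graphs over $I_j\times\{|(z,x_0)|<\eta\}$. With $n=29$, it follows that
$$\mathcal H^{n-5}(\Sing(A)\cap U)\geq c\,\eta^{23}\sum_{j\text{ large}}(2^j+1)\,2^{-j-1}=\infty.$$
For $n>29$ we take the product with $\R^{n-29}$. Dilating a small ball about the origin to unit size makes the metric as close as we wish to the Euclidean one. \qed

\section{Some open questions}
\subsection{Lower dimensions and analytic metrics}
The geometry of our example uses only the six variables $(X,x)$. The other $23$ serve to turn the correction of the metric into linear algebra. In dimension five there is no direction along which a chain could be opened, so a counterexample there would need a different mechanism.

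\begin{question}
Does Theorem \ref{main} hold for all $n\geq6$? Are the singularities of a stationary connection on a $5$-manifold isolated?
\end{question}

By Theorem \ref{flat}, a positive answer to the second part cannot come with a bound in terms of the energy. The same applies to the next question.

\begin{question}
Is $\mathcal H^{n-5}(\Sing(A))$ locally finite when the metric is real analytic?
\end{question}

\subsection{Small structure groups}
At our junctions, two dipoles in commuting subgroups pull in opposite directions. Inside a single $SU(2)$ they would interact.

\begin{question}
Do Theorems \ref{main} and \ref{flat} hold for $G=SU(2)$?
\end{question}

\begin{thebibliography}{DHLS}
\bibitem[BPST]{BPST} A. Belavin, A. Polyakov, A. Schwartz, Yu. Tyupkin, \emph{Pseudoparticle solutions of the Yang--Mills equations}, Phys. Lett. B 59 (1975).
\bibitem[Br]{Br} S. Brendle, \emph{On the construction of solutions to the Yang--Mills equations in higher dimensions}, arXiv:math/0302093.
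\bibitem[BCL]{BCL} H. Brezis, J.-M. Coron, E. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986).
\bibitem[CR]{CR} R. Caniato, T. Rivi\`ere, \emph{Coulomb gauges and regularity for stationary weak Yang--Mills connections in supercritical dimension}, arXiv:2411.19910.
\bibitem[DHLS]{DHLS} C. De Lellis, J. Hirsch, Z. Lihn, L. Spolaor, \emph{Stationary varifolds with singularities II}, arXiv:2609.20647.
\bibitem[DKW]{DKW} M. del Pino, M. Kowalczyk, J. Wei, \emph{On De Giorgi's conjecture in dimension $N\geq9$}, Ann. of Math. 174 (2011).
\bibitem[HLW]{HLW} X. Han, J. Li, Y. Wen, \emph{Nonclosure of stationary Yang--Mills connections under weak convergence}, arXiv:2609.23338.
\bibitem[HLP]{HLP} R. Hardt, F.-H. Lin, C.-C. Poon, \emph{Axially symmetric harmonic maps minimizing a relaxed energy}, Comm. Pure Appl. Math. 45 (1992).
\bibitem[JLY]{JLY} W. Jiang, C. Li, W. Yu, \emph{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443.
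\bibitem[LM]{LM} R. Lockhart, R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem[MP]{MP} V. Maz'ya, B. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Math. Nachr. 81 (1978).
\bibitem[MR]{MR} Y. Meyer, T. Rivi\`ere, \emph{A partial regularity result for a class of stationary Yang--Mills fields in high dimension}, Rev. Mat. Iberoamericana 19 (2003).
\bibitem[NV]{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).
\bibitem[Pan]{Pan} Y. Pan, \emph{Unique continuation for Schr\"odinger operators with singular potentials}, Comm. Partial Differential Equations 17 (1992).
\bibitem[P1]{P1} M. Petrache, \emph{Notes on a slice distance for singular $L^p$-bundles}, arXiv:1204.0175.
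\bibitem[P2]{P2} M. Petrache, \emph{Interior partial regularity for minimal $L^p$-vectorfields with integer fluxes}, arXiv:1204.0209.
\bibitem[PR1]{PR1} M. Petrache, T. Rivi\`ere, \emph{Weak closure of singular abelian $L^p$-bundles in $3$ dimensions}, Geom. Funct. Anal. 21 (2011).
\bibitem[PR2]{PR2} M. Petrache, T. Rivi\`ere, \emph{The resolution of the Yang--Mills Plateau problem in super-critical dimensions}, Adv. Math. 316 (2017).
\bibitem[Pr]{Pr} P. Price, \emph{A monotonicity formula for Yang--Mills fields}, Manuscripta Math. 43 (1983).
\bibitem[Ri]{Ri} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. 175 (1995).
\bibitem[Si]{Si} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023).
\bibitem[TT]{TT} T. Tao, G. Tian, \emph{A singularity removal theorem for Yang--Mills fields in higher dimensions}, J. Amer. Math. Soc. 17 (2004).
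\bibitem[Ti]{Ti} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).
\bibitem[Wa]{Wa} Y. Wang, \emph{Quantitative stratification of stationary connections}, arXiv:1610.00351.
\end{thebibliography}

\end{document}
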